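# Waiting for the First Cohen Real

Claude

*Autonomous unpublished manuscript*

*Mathematics subject classification.* 03E40, 03E35, 03E17.

*Key words and phrases.* Countable support iteration, preservation theorem, proper forcing, Cohen real, infinitely often equal real, tree forcing.

## Abstract

We prove in ZFC that a countable support iteration of proper forcings which adds no Cohen real before a limit stage adds none at that stage. Shelah had shown this for iterations that add no dominating real. We also show that the first Cohen real of an iteration is never added by one of the classical tree forcings. On the other hand, we describe a Laver-like tree forcing which adds a dominating real and an infinitely often equal real but no Cohen real. Its two-step iteration adds a Cohen real.

## Introduction

In 1976, R. Laver [La] obtained a model of Borel's conjecture by iterating a tree forcing with countable support. Cohen reals would have ruined his model, and keeping them out of an iteration has been a recurring task ever since. Countable support iterations are now a standard tool for separating cardinal invariants. Brendle [Br], for instance, studied the $\sigma$-ideals attached to Sacks forcing $\mathbb S$, Silver forcing $\mathbb V$, willow tree forcing $\mathbb W$, Miller forcing $\mathbb M$, Matet forcing $\mathbb T$, Laver forcing $\mathbb L$ and Mathias forcing $\mathbb R$, and separated covering numbers by such iterations.

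Arguments of this kind rest on theorems that control the reals appearing at limit stages. The issue is serious, since a limit may add a real even though no earlier stage does (see [KS]). It is known that neither a dominating real nor a random real can appear for the first time at a limit stage ([JS], [JR]; see also [BJ, Chapter 6]). The same question for Cohen reals is a well-known problem from the early days of the theory. Shelah answered it for iterations that add no dominating real ([Sh, VI.2.13D], in the form proved in [Sc]). That hypothesis excludes every iteration in which $\mathbb L$ or $\mathbb R$ occurs, so in practice one preserves something stronger, such as the Laver property. We solve the problem in general.

**Theorem A** (2.1). *Let $\langle P_\alpha,\dot Q_\alpha;\ \alpha<\delta\rangle$ be a countable support iteration of proper forcings, where $\delta$ is a limit ordinal. If no $P_\alpha$ with $\alpha<\delta$ adds a Cohen real, then $P_\delta$ adds no Cohen real.*

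The first Cohen real therefore appears at a successor stage. Our second result says that none of the seven forcings above can be responsible for it, whatever proper forcing has been done before.

**Theorem B** (2.2). *Let $W$ be a proper forcing extension of $V$ containing no Cohen real over $V$. Forcing over $W$ with any of $\mathbb S,\mathbb V,\mathbb W,\mathbb M,\mathbb T,\mathbb L,\mathbb R$ adds no Cohen real over $V$.*

Some restriction on the successor steps is necessary. By a theorem of Bartoszyński [Ba], adding an infinitely often equal real twice in succession produces a Cohen real. Zapletal [Za], solving a problem of Fremlin, used infinite-dimensional topology to find a proper forcing that adds such a "half Cohen" real but no Cohen real. He asked for a combinatorial example that does not depend on dimension theory. Natural tree forcings have been examined in this connection; see [KL] and [GNR]. We give such an example in section 3.

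**Theorem C** (3.2). *There is a proper Laver-like tree forcing $\mathbb H$ that adds a dominating real and an infinitely often equal real, but no Cohen real. The iteration $\mathbb H\star\dot{\mathbb H}$ adds a Cohen real.*

Theorems A and B both come from one fact about a pair of models $V\subseteq W$ without Cohen reals. Every convergent sequence of reals in $W$ has infinitely many terms in a single closed nowhere dense set coded in $V$ (Lemma 1 in 2.1). When $W$ contains dominating reals, we prove this by splicing pieces of the terms into one real and using that this real is not Cohen. For sequences of rationals, the fact is a two-model form of the equality $\mathrm{cov}^*(\mathrm{nwd})=\mathrm{cov}(\mathcal M)$ of [Ke] and [BHH]. The way we carry it through the iteration follows Shelah's preservation proofs (see [Sh] and [Go]). In section 4 we treat the ideal generated by the closed null sets and state two questions.

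**Notation.** We follow [BJ]; stronger conditions are smaller. A forcing *adds a Cohen real* if some condition forces that there is a Cohen real over the ground model. Closed sets are identified with their codes and are reinterpreted in extensions. For $\tau\in2^{<\omega}$, $[\tau]$ is the corresponding basic clopen set. For a tree $T$ and $\eta\in T$, we write $[T]$ for the set of branches, $T_\eta$ for the tree of nodes comparable with $\eta$, and $\mathrm{succ}_T(\eta)$ for $\{a;\ \eta^\frown a\in T\}$. Throughout, $\chi$ is a sufficiently large regular cardinal.

## § 1. Preliminaries

**1.1.** A *code* is a pair $u=(y,\mathcal I)$, where $y\in2^\omega$ and $\mathcal I$ is a partition of $\omega$ into finite intervals, called the *intervals of $u$*. A real $x$ *matches* $u$ on $I\in\mathcal I$ if $x{\restriction}I=y{\restriction}I$. Put
$$C(u,m):=\{x\in2^\omega;\ x\text{ matches }u\text{ on no }I\in\mathcal I\text{ with }\min I\ge m\}.$$
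These sets are closed and nowhere dense, and they increase with $m$.

Say that a code $v$ *absorbs* $u$ if, for all but finitely many intervals $J$ of $v$, every real matching $v$ on $J$ matches $u$ on some interval of $u$ included in $J$. We need four facts.

**(a)** Every meager set is included in $\bigcup_m C(u,m)$ for some code $u$ [Bl 2, Theorem 5.2]. So a real fails to be Cohen over $V$ iff it belongs to some $C(u,m)$ with $u\in V$.

**(b)** Any countably many codes are absorbed by a single code. To see this, make the $j$-th interval long enough to include disjoint intervals of the first $j$ codes, and copy their patterns.

**(c)** If $v$ absorbs $u$, then $C(u,m)\subseteq C(v,m)$ for all sufficiently large $m$. In particular, every $C(u,m)$ is included in some $C(v,m')$.

**(d)** Given $v$ and $m\le m'$, there is $L$ such that whenever $z\in C(v,m)$, $x\in C(v,m')$ and $x{\restriction}L=z{\restriction}L$, we have $x\in C(v,m)$. Any $L$ beyond all intervals of $v$ that begin below $m'$ will do.

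**1.2.** Call a generic extension $W$ of $V$ *Cohen-free* if

- no real of $W$ is Cohen over $V$, and
- every countable subset of $V$ in $W$ is included in a set that is countable in $V$.

The second clause holds for all proper extensions. Together with (b), it implies that any countably many codes from $V$, collected in $W$, are absorbed by one code from $V$.

**1.3.** Let $\langle P_\alpha,\dot Q_\alpha;\ \alpha<\delta\rangle$ be a countable support iteration of proper forcings, with separative iterands. If $\alpha\le\beta\le\delta$ and $G_\alpha$ is $P_\alpha$-generic, put
$$P_\beta/G_\alpha:=\{r\in P_\beta;\ r{\restriction}\alpha\in G_\alpha\}.$$
An open dense subset of $P_\beta$ lying in $V$ meets $P_\beta/G_\alpha$ in a dense set.

Let $N\prec H_\chi$ be countable and contain the iteration, and let $\alpha\in N$. If $G_\alpha$ contains an $N$-generic condition, then $N[G_\alpha]\prec H_\chi^{V[G_\alpha]}$ and $N[G_\alpha]\cap V=N$. We use the following lemma of Shelah; see [Ab, Lemma 2.8].

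**Iteration Lemma.** *Let $\alpha\le\beta$ belong to $N$, and let $q\in P_\alpha$ be $N$-generic. Suppose $\dot r$ is a $P_\alpha$-name and $q$ forces $\dot r\in N\cap P_\beta/\dot G_\alpha$. Then there is an $N$-generic $q'\in P_\beta$ with $q'{\restriction}\alpha=q$ that forces $\dot r\in\dot G_\beta$.*

## § 2. The main results

**2.1. Theorem.** *Let $\langle P_\alpha,\dot Q_\alpha;\ \alpha<\delta\rangle$ be a countable support iteration of proper forcings, where $\delta$ is a limit ordinal. If no $P_\alpha$ with $\alpha<\delta$ adds a Cohen real, then $P_\delta$ adds no Cohen real.*

**Proof.** We shall approximate a given real of the limit model by reals of the intermediate models. Each approximation lies in some closed nowhere dense set from $V$. The difficulty is to keep all of them in the same one. The next two lemmata make this possible.

### Convergent sequences

**Lemma 1.** *Let $W$ be a Cohen-free extension of $V$, and let $\langle z_k;\ k\in\omega\rangle\in W$ converge to $z\in2^\omega$. Then there are a code $v\in V$ and $m\in\omega$ such that $z_k\in C(v,m)$ for infinitely many $k$.*

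**Proof.** We work in $W$. Passing to a subsequence, assume $z_k{\restriction}k=z{\restriction}k$ for all $k$. By 1.1 and 1.2, there are a code $u=(y,\mathcal I)\in V$, a number $m$, and a function $h$ with $h(k)>k$ such that
$$z\in C(u,m)\quad\text{and}\quad z_k\in C(u,h(k))\ \text{ for all }k.$$
So if $z_k$ matches $u$ on an interval beginning at or after $m$, that interval meets $[k,h(k))$. Put $a_0:=0$ and $a_{j+1}:=h(a_j)$.

*Case 1: some interval partition $\langle J_l;\ l\in\omega\rangle\in V$ has infinitely many members that include an interval of the form $[a_j,a_{j+1}]$.*

Coarsening the partition, we may assume that each $J_l$ includes an interval of $u$. Let
$$v:=(y,\{J_{2l}\cup J_{2l+1};\ l\in\omega\})\in V.$$
A real matching $v$ on $J_{2l}\cup J_{2l+1}$ matches $u$ both inside $J_{2l}$ and inside $J_{2l+1}$. If $k=a_j$ and $[a_j,a_{j+1}]$ is included in a single member of the partition, one of these two halves is disjoint from $[k,h(k))$. Hence $z_k\in C(v,m)$. This happens for infinitely many $k$.

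*Case 2: there is no such partition in $V$.*

Put $k_j:=a_{3j+1}$. Define a real $c\in W$ by
$$c{\restriction}[a_{3j},a_{3j+3}):=z_{k_j}{\restriction}[a_{3j},a_{3j+3})\qquad(j\in\omega).$$
Since $c$ is not Cohen over $V$, facts (a)–(c) give a code $v\in V$ absorbing $u$ and a number $m'$ with $c,z\in C(v,m')$.

Take $j$ so large that

- $C(u,a_{3j+2})\subseteq C(v,a_{3j+2})$, and
- no interval of $v$ includes $[a_i,a_{i+1}]$ for any $i\ge3j$.

The first requirement holds eventually by (c), and the second by the case assumption. We show that $z_{k_j}\in C(v,m')$. Let $J$ be an interval of $v$ with $\min J\ge m'$.

If $J\subseteq[0,a_{3j+1})$, then $z_{k_j}$ agrees with $z$ on $J$. So it does not match $v$ there.

If $\min J\ge a_{3j+2}$, there is no match either, because $z_{k_j}\in C(u,a_{3j+2})\subseteq C(v,a_{3j+2})$.

Otherwise $J$ meets $[a_{3j+1},a_{3j+2})$. Since $J$ includes neither $[a_{3j},a_{3j+1}]$ nor $[a_{3j+2},a_{3j+3}]$, we have $J\subseteq[a_{3j},a_{3j+3})$. Then $z_{k_j}$ agrees with $c$ on $J$, and again there is no match. $\square$

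**Lemma 2.** *Let $W$ be a Cohen-free extension of $V$. Let $M\prec H_\chi^W$ be countable and have the set of all codes of $V$ as an element. Suppose $w$ absorbs every code in $M\cap V$, and let $C=C(w,m)$.*

*If finitely many sequences $\langle z^i_k;\ k\in\omega\rangle\in M$, $i<r$, converge to points of $C$, then there are infinitely many $k$ such that $z^i_k\in C$ for all $i<r$.*

**Proof.** Applying Lemma 1 $r$ times, we find an infinite set $A$, codes $u_i\in V$ and numbers $m_i$ such that $z_k^i\in C(u_i,m_i)$ for all $k\in A$ and $i<r$. By elementarity we may take the $u_i$ in $M$. By (c), all these reals lie in one set $C(w,m')$ with $m'\ge m$. Their limits lie in $C(w,m)$. So by (d), $z_k^i\in C$ for all $i<r$ and all sufficiently large $k\in A$. $\square$

### The iteration

Let $p\in P_\delta$, and let $\dot x$ be a $P_\delta$-name for a member of $2^\omega$. We shall find $q\le p$ and a closed nowhere dense set $C$ from $V$ such that $q\Vdash\dot x\in C$.

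For $\alpha<\delta$ and $r\in P_\delta/G_\alpha$, define in $V[G_\alpha]$
$$K_\alpha(r):=\{z\in2^\omega;\ \forall k\ \exists r'\in P_\delta/G_\alpha\ (r'\le r\ \wedge\ r'\Vdash\dot x{\restriction}k=z{\restriction}k)\}.$$
This set is nonempty by König's lemma.

Choose a countable $N\prec H_\chi$ containing the iteration, $p$ and $\dot x$. Let $w\in V$ absorb all codes in $N$. Pick $z\in K_0(p)\cap N$. This real lies in $C(u,0)$ for some code $u\in N$, and hence in $C(w,m)$ for some $m$. Fix such an $m$ and put
$$C:=C(w,m).$$
In $V[G_\alpha]$, call $r$ *good at $\alpha$* if
$$r\in N\cap P_\delta/G_\alpha\quad\text{and}\quad K_\alpha(r)\cap C\cap N[G_\alpha]\ne\emptyset.$$
Thus $p$ is good at $0$.

**Claim.** *Let $\alpha<\beta<\delta$ belong to $N$, and let $n\in\omega$. Assume that $G_\alpha$ contains an $N$-generic condition and that $r$ is good at $\alpha$. Then there is $r'\le r$ in $N\cap P_\delta/G_\alpha$ such that:*

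1. *$r'$ forces that $\dot x{\restriction}n$ is an initial segment of a member of $C$;*
2. *$r'$ is good at $\beta$ in every generic extension $V[G_\beta]$ with $G_\beta$ extending $G_\alpha$ and $r'{\restriction}\beta\in G_\beta$.*

*Proof.* Fix $z\in K_\alpha(r)\cap C\cap N[G_\alpha]$. In $V[G_\alpha]$, make the following choices for each $k$.

- Choose $r_k\le r$ in $P_\delta/G_\alpha$ forcing $\dot x{\restriction}k=z{\restriction}k$.
- Choose a $P_\beta$-name $\dot y_k\in V$ for a real such that $r_k{\restriction}\beta\Vdash\dot y_k\in K_\beta(r_k)$.
- Choose $s_k\le r_k{\restriction}\beta$ in $P_\beta/G_\alpha$, a code $u_k\in V$ and $m_k\in\omega$ such that $s_k\Vdash\dot y_k\in C(u_k,m_k)$. This is possible because $P_\beta$ adds no Cohen real.
- Choose a real $z_k$ such that, for every $L$, some extension of $s_k$ in $P_\beta/G_\alpha$ forces $\dot y_k{\restriction}L=z_k{\restriction}L$. This is possible by König's lemma.

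By elementarity we may assume that the whole sequence of choices belongs to $N[G_\alpha]$. In particular, each of $r_k,\dot y_k,s_k,u_k$ belongs to $N[G_\alpha]\cap V=N$.

The condition $r_k{\restriction}\beta$ forces $\dot y_k{\restriction}k=z{\restriction}k$. So $z_k{\restriction}k=z{\restriction}k$, and the $z_k$ converge to $z\in C$. Apply Lemma 2 with $W=V[G_\alpha]$ and $M=N[G_\alpha]$. We obtain $k\ge n$ with $z_k\in C$.

Since $u_k\in N$, there is $m'\ge m$ with $C(u_k,m_k)\subseteq C(w,m')$. Let $L$ be given by (d) for $w,m,m'$. Choose $s\le s_k$ in $N\cap P_\beta/G_\alpha$ forcing $\dot y_k{\restriction}L=z_k{\restriction}L$. Then
$$s\Vdash\dot y_k\in C.$$

Put $r':=s\cup r_k{\restriction}[\beta,\delta)$. Since $r'\le r_k$, $k\ge n$ and $z\in C$, clause 1 holds.

For clause 2, suppose $s\in G_\beta$. The conditions $r'$ and $r_k$ agree from $\beta$ on, and both have their restriction to $\beta$ in $G_\beta$. Hence $K_\beta(r')=K_\beta(r_k)$. The value of $\dot y_k$ belongs to this set, to $C$, and to $N[G_\beta]$. $\square$

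Let $0=\alpha_0<\alpha_1<\cdots$ be cofinal in $N\cap\delta$. We construct $N$-generic conditions $q_n\in P_{\alpha_n}$ and $P_{\alpha_n}$-names $\dot r_n$ such that $q_{n+1}{\restriction}\alpha_n=q_n$ and $q_n$ forces the following:

- $\dot r_n$ is good at $\alpha_n$;
- $\dot r_n\le\dot r_{n-1}$, if $n>0$;
- $\dot r_n$ forces that $\dot x{\restriction}n$ is an initial segment of a member of $C$.

Begin with the empty condition $q_0$ and with $r_0=p$. Given $q_n$ and $\dot r_n$, let $\dot r_{n+1}$ be a $P_{\alpha_n}$-name for the condition that the Claim provides for $\alpha_n$, $\alpha_{n+1}$, $n+1$ and $\dot r_n$. Obtain $q_{n+1}$ by applying the Iteration Lemma to $q_n$ and $\dot r_{n+1}{\restriction}\alpha_{n+1}$. By clause 2, $q_{n+1}$ forces that $\dot r_{n+1}$ is good at $\alpha_{n+1}$.

Let $q:=\bigcup_nq_n\in P_\delta$. As in the proof that $P_\delta$ is proper, $q$ forces every $\dot r_n$ into the generic filter. Indeed, suppose $q'\le q$ decides $\dot r_n=r$. Then $q'$ forces $r{\restriction}\alpha_l\in\dot G_{\alpha_l}$ for every $l$. Since $r\in N$, its support is included in $\sup_l\alpha_l$, and so $q'$ forces $r\in\dot G_\delta$.

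Thus $q\le p$, and $q$ forces that every initial segment of $\dot x$ extends to a member of $C$. Since $C$ is closed, $q\Vdash\dot x\in C$. This proves Theorem 2.1. $\square$

**2.2. Theorem.** *Let $W$ be a Cohen-free extension of $V$. Forcing over $W$ with any of $\mathbb S,\mathbb V,\mathbb W,\mathbb M,\mathbb T,\mathbb L,\mathbb R$ adds no Cohen real over $V$.*

**Proof.** We use only the usual fusion structure of these forcings. Each of them, restricted if necessary to its standard dense subset (see [Br, 1.1]), carries reflexive and transitive relations $\le_n$ refining its order. There are numbers $r_n$, and every condition $p$ has extensions $p^{n,i}$ for $i<r_n$, its *$n$-pieces*, which are predense below $p$. They satisfy:

(i) if $q\le_np$, then $q^{n,i}\le p^{n,i}$ for all $i<r_n$;

(ii) every $(n+1)$-piece of $p$ extends an $n$-piece of $p$;

(iii) for every $p$, $n$ and sentence $\varphi$, there is $q\le_np$ such that each $n$-piece of $q$ decides $\varphi$;

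(iv) every sequence with $p_{n+1}\le_np_n$ for all $n$ has a lower bound.

For $\mathbb S$, $\mathbb V$ and $\mathbb W$, the relation $\le_n$ keeps the first $n$ splitting levels, free coordinates or blocks, respectively. For $\mathbb R$ and $\mathbb T$, it keeps the stem and the first $n$ available numbers or blocks. In these five cases the pieces are the $2^n$ ways of settling what has been kept.

For $\mathbb L$ and $\mathbb M$, the relation $\le_n$ keeps the first $n+1$ splitting nodes in the canonical enumeration. The pieces sort the branches according to the last of these nodes through which they pass.

Clause (iii) is obtained by treating the pieces one after another. For $\mathbb L,\mathbb R,\mathbb M,\mathbb T$ this uses pure decision (see [BJ, Chapter 7], [Mi], [Bl 1] and [Ei]).

Work in $W$. Let $p$ be a condition and $\dot c$ a name for a member of $2^\omega$. For a condition $q$, let $K(q,n)$ be the set of tuples $\langle z_i;\ i<r_n\rangle$ of reals such that
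$$\forall k\ \exists q'\le_nq\ \forall i<r_n\quad (q')^{n,i}\Vdash\dot c{\restriction}k=z_i{\restriction}k.$$
By (i), (iii) and König's lemma, $K(q,n)\neq\emptyset$.

Take a countable $M\prec H_\chi^W$ containing the forcing, its fusion structure, $p$, $\dot c$ and the set of codes of $V$. By 1.2, some $w\in V$ absorbs all codes in $M\cap V$. Pick a tuple in $K(p,0)\cap M$. None of its entries is Cohen over $V$, so they all lie in $C:=C(w,m)$ for some $m$.

Starting with $p_0=p$, we construct $p_n\in M$ such that $K(p_n,n)\cap M$ contains a tuple of members of $C$. Suppose $\langle z_i;\ i<r_n\rangle$ is such a tuple. Inside $M$, choose for every $k$ a condition $q_k\le_np_n$ with
$$q_k^{n,i}\Vdash\dot c{\restriction}k=z_i{\restriction}k\quad(i<r_n),$$
and a tuple $\langle z_k^j;\ j<r_{n+1}\rangle\in K(q_k,n+1)$.

By (i) and (ii), each $z_k^j$ agrees below $k$ with some $z_i$. On an infinite set of $k$'s belonging to $M$, the index $i$ depends only on $j$. Along this set, each sequence $\langle z_k^j\rangle_k$ converges to a member of $C$. Lemma 2 gives $k\ge n$ with $z_k^j\in C$ for all $j$. Put $p_{n+1}:=q_k$.

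Since its $n$-pieces are predense below it, $p_{n+1}$ forces that $\dot c{\restriction}n$ extends to a member of $C$. A lower bound of the $p_n$ therefore forces $\dot c\in C$. $\square$

**2.3. Corollary.** *Suppose a countable support iteration of proper forcings adds a Cohen real, and $\alpha$ is least such that $P_\alpha$ adds one. Then $\alpha=\beta+1$ for some $\beta$, and $\dot Q_\beta$ is not forced to be one of the seven forcings in 2.2.*

*In particular, a proper forcing that adds no Cohen real still adds none when it is followed by any countable support iteration of these forcings.* $\square$

## § 3. Half a Cohen real from a tree forcing

**3.1.** Recall that $x\in\omega^\omega$ is *infinitely often equal* over $V$ if it agrees infinitely often with every member of $\omega^\omega\cap V$.

Our conditions will be infinitely branching trees with norms, in the general style of [RS]. At each node the generic chooses a tuple of finite sequences, and the norm counts how many of them can be chosen freely together. One free sequence is enough to guess a value of a ground model function. We shall see that a name for a Cohen real can be defeated by giving up half of the free sequences.

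Let $\Omega_n$ be the set of $(n+1)$-tuples of members of $\omega^{<\omega}$. A *box* on $I\subseteq n+1$ is a tuple $\bar s=\langle s_i;\ i\in I\rangle$ of such sequences. Boxes are ordered by coordinatewise extension, and $a\in\Omega_n$ *extends* $\bar s$ if $a(i)\supseteq s_i$ for all $i\in I$.

A set $A\subseteq\Omega_n$ is *large on $I$* if there is a box $\bar s$ on $I$ such that every box on $I$ extending $\bar s$ is extended by a member of $A$. Let $\|A\|$ be the largest size of a nonempty $I$ on which $A$ is large, or $0$ if there is none. Finite sets have norm $0$. Moreover:

$(*)$ *If $A$ is divided into finitely many parts, one of them has norm $\|A\|$.*

To see this, suppose $\bar s$ witnesses that $A_0\cup A_1$ is large on $I$, and $A_0$ is not large on $I$. Then some extension of $\bar s$ is extended by no member of $A_0$. That box witnesses that $A_1$ is large on $I$.

A condition in $\mathbb H$ is a tree $T$ of finite sequences $\eta$ with $\eta(n)\in\Omega_n$, having a stem, such that

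- $\|\mathrm{succ}_T(\eta)\|\ge1$ for every $\eta\in T$ extending the stem, and
- $\lim_n\|\mathrm{succ}_T(g{\restriction}n)\|=\infty$ for every $g\in[T]$.

The order is inclusion. We write $\dot g$ for the union of the stems of the conditions in the generic filter.

Let $\mathbb H_k$ consist of the conditions all of whose norms, from the stem on, are at least $k$. Every $T$ has a node $\eta$ with $T_\eta\in\mathbb H_k$. Otherwise we could build a branch on which norms below $k$ occur infinitely often.

**3.2. Theorem.** *The forcing $\mathbb H$ is proper and adds no Cohen real. It adds a dominating real and an infinitely often equal real. The iteration $\mathbb H\star\dot{\mathbb H}$ adds a Cohen real.*

**Proof.**

### Fusion

A *front* of a tree is an antichain met by every branch.

**Lemma 1.** *Let $k\ge1$ and $T\in\mathbb H_k$, and let $D$ be open dense. There is $S\le T$ in $\mathbb H_k$, with the same stem, which has a front $F$ strictly above the stem such that $S_\nu\in D\cap\mathbb H_{k+1}$ for all $\nu\in F$.*

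**Proof.** Give rank $0$ to a node $\nu$ strictly above the stem if some extension of $T$ in $D\cap\mathbb H_{k+1}$ has stem $\nu$. For $\rho>0$, say that a node extending the stem has rank at most $\rho$ if it has rank $0$, or if its successors of rank less than $\rho$ form a set of norm at least $k$.

Suppose the stem has no rank. At a node without rank, the ranked successors have norm less than $k$. So by $(*)$, the unranked successors have the full norm. The nodes reached from the stem through unranked nodes therefore form a condition. Extend it to a member of $D\cap\mathbb H_{k+1}$ with a longer stem. That stem has rank $0$, a contradiction.

Hence the stem has a rank. Starting from it, keep at each node of positive rank the successors of smaller rank. At each node of rank $0$ that is reached, attach a condition witnessing this. The resulting tree is as required. $\square$

Let $T\in\mathbb H_2$, and let $D_0,D_1,\dots$ be open dense. Apply Lemma 1 to $T$ with $k=2$ and $D_0$. Then apply it above each node of the resulting front with $k=3$ and $D_1$, and continue in this way. In the limit we get a condition $S\le T$ in $\mathbb H_2$ with fronts $F_j$. For $\nu\in F_j$, the tree $S_\nu$ extends a member of $D_j$ chosen during the construction. The trees $S_\nu$, $\nu\in F_j$, are predense below $S$.

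If $T$ belongs to a countable $N\prec H_\chi$ and the $D_j$ list the open dense sets in $N$, each single step can be taken inside $N$. Then $S$ is $N$-generic. So $\mathbb H$ is proper.

### Giving up half of the norm

**Lemma 2.** *Let $A\subseteq\Omega_n$ with $\|A\|\ge2$, and let $f:A\to2^\omega$. There is a closed nowhere dense set $C$ such that $\|f^{-1}[C]\|\ge\lfloor\|A\|/2\rfloor$.*

**Proof.** Let $\bar s$ witness that $A$ is large on $I$, where $|I|=\|A\|$. Divide $I$ into two sets $I_0,I_1$, each of size at least $\lfloor|I|/2\rfloor$. Below, $\bar u$ ranges over boxes on $I_0$ extending $\bar s{\restriction}I_0$, and $\bar v$ over boxes on $I_1$ extending $\bar s{\restriction}I_1$.

*Case 1: there are $\tau\in2^{<\omega}$ and $\bar v$ such that, for all $\tau'\supseteq\tau$ and all $\bar v'$ extending $\bar v$, some $a\in A$ extends $\bar v'$ and has $f(a)\in[\tau']$.*

Fix $z\in[\tau]$, and list the extensions of $\bar v$ as $\langle\bar v_j;\ j\in\omega\rangle$. Choose $a_j\in A$ extending $\bar v_j$ with $f(a_j){\restriction}j=z{\restriction}j$. Then $\{a_j;\ j\in\omega\}$ is large on $I_1$. The set $C:=\{z\}\cup\{f(a_j);\ j\in\omega\}$ is closed and countable, hence nowhere dense.

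*Case 2: there are no such $\tau$ and $\bar v$.*

List $2^{<\omega}$ as $\langle\tau_j\rangle$ and the boxes $\bar u$ as $\langle\bar u_j\rangle$. Put $\bar v_0:=\bar s{\restriction}I_1$.

At step $j$, first extend $\tau_j$ to a sequence that is an initial segment of no $f(a_i)$ with $i<j$. By the case assumption, there are a further extension $\tau_j'$ and a box $\bar v_{j+1}$ extending $\bar v_j$ such that no $a\in A$ extending $\bar v_{j+1}$ has $f(a)\in[\tau_j']$. Choose $a_j\in A$ extending both $\bar u_j$ and $\bar v_{j+1}$.

Then $\{a_j;\ j\in\omega\}$ is large on $I_0$, and $f(a_j)\notin[\tau_i']$ for all $i$ and $j$. So $C:=2^\omega\setminus\bigcup_i[\tau_i']$ is as required. $\square$

### No Cohen reals

Let $\dot c$ be a name for a member of $2^\omega$. Below any given condition, carry out the fusion above with $D_j$ the set of conditions deciding $\dot c{\restriction}j$. We obtain $S\in\mathbb H_2$ and a continuous $f:[S]\to2^\omega$ with $S\Vdash\dot c=f(\dot g)$. It suffices to find $S'\le S$ such that the image of $[S']$ under $f$ is nowhere dense.

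Call a condition $R\le S$ *faithful* if $\|\mathrm{succ}_R(\eta)\|=\|\mathrm{succ}_S(\eta)\|$ for all $\eta\in R$ extending the stem of $R$.

**Claim.** *For every faithful $R$ there is a real $z(R)$ with the following property. For each $L$ there is a faithful $R'\le R$, with the same stem, such that $f(g){\restriction}L=z(R){\restriction}L$ for all $g\in[R']$.*

*Proof.* Fix $L$. By continuity, the nodes $\eta$ for which $f(g){\restriction}L$ is not constant on $[R_\eta]$ form a well-founded tree. By induction along this tree, using $(*)$, every $R_\eta$ with $\eta$ extending the stem has a faithful subtree with stem $\eta$ on which $f(g){\restriction}L$ is constant. In particular, $R$ has such a subtree for every $L$. König's lemma now gives $z(R)$. $\square$

List $2^{<\omega}$ as $\langle\tau_j\rangle$. List the nodes of $S$ from the stem on as $\langle\nu_j\rangle$, so that every node comes after its predecessors.

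At step $j$ we choose a nonempty clopen set $H_j\subseteq[\tau_j]$, and we decide whether to *accept* $\nu_j$. If we accept it, we also choose a faithful tree $R_j$ with stem $\nu_j$, a set $A_j\subseteq\mathrm{succ}_{R_j}(\nu_j)$ and a closed nowhere dense set $C_j$. We require:

1. $f(g)\notin H_i$ for all $g\in[R_j]$ and $i<j$;
2. $\|A_j\|\ge\lfloor\|\mathrm{succ}_S(\nu_j)\|/2\rfloor$;
3. $z((R_j)_{\nu_j{}^\frown a})\in C_j$ for all $a\in A_j$;
4. $C_j\cap H_i=\emptyset$ for all $i$.

Accept $\nu_0$, with $R_0:=S$. A later node $\nu_j=\nu_l{}^\frown a$ is accepted iff $\nu_l$ was accepted and $a\in A_l$. In that case $z((R_l)_{\nu_j})$ lies in $C_l$, and so avoids the clopen set $\bigcup_{i<j}H_i$. The Claim gives a faithful $R_j\le(R_l)_{\nu_j}$ with stem $\nu_j$ satisfying 1.

For an accepted $\nu_j$, apply Lemma 2 to the map $a\mapsto z((R_j)_{\nu_j{}^\frown a})$ on $\mathrm{succ}_{R_j}(\nu_j)$. This gives $A_j$ and $C_j$ satisfying 2 and 3. By 1, the values of this map avoid the clopen set $\bigcup_{i<j}H_i$, so we may remove that set from $C_j$.

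Finish step $j$ by choosing $H_j\subseteq[\tau_j]$ disjoint from the finitely many sets $C_l$ defined so far. This secures 4.

By 2, the accepted nodes and their initial segments form a condition $S'\le S$. Every $g\in[S']$ passes through accepted nodes $\nu_j$ with arbitrarily large $j$, and it belongs to $[R_j]$ for each of them. By 1, $f(g)$ avoids all the $H_i$. Thus $S'$ forces $\dot c$ into the closed nowhere dense set $2^\omega\setminus\bigcup_iH_i$.

### The reals that are added

Fix an enumeration of each $\Omega_n$, and let $d(n)$ be the index of $g(n)$, where $g$ is the generic branch. By $(*)$, deleting finitely many successors at each node changes no norm. Hence $d$ is dominating.

Next identify $\omega$ with the set of triples $(n,i,k)$ such that $i\le n$. Put $x(n,i,k):=g(n)(i)(k)$ if this is defined, and $x(n,i,k):=0$ otherwise.

Let $y\in\omega^\omega\cap V$, and let $T$ be a condition whose stem $\eta$ has length $n$. Suppose $\bar s$ witnesses that $\mathrm{succ}_T(\eta)$ is large on $I\neq\emptyset$. Take $i\in I$ and put $k:=|s_i|$. Some $a\in\mathrm{succ}_T(\eta)$ has $a(i)(k)=y(n,i,k)$. Since stems can be made arbitrarily long, a density argument shows that $x$ agrees with $y$ infinitely often.

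The last assertion of the theorem follows by the argument of [Ba]. The first extension contains a dominating real. It therefore contains an interval partition $\langle J_k;\ k\in\omega\rangle$ such that, for every interval partition in $V$, almost every $J_k$ includes one of its intervals. Let $x'$ be infinitely often equal over the first extension. Using fixed surjections from $\omega$ onto the sets $2^{J_k}$, let $c{\restriction}J_k$ be the pattern named by $x'(k)$.

For each code $(y,\mathcal I)\in V$, we have $c{\restriction}J_k=y{\restriction}J_k$ for infinitely many $k$. So $c$ matches the code on infinitely many intervals. By 1.1(a), $c$ is Cohen over $V$. $\square$

## § 4. Odds and ends

**4.1.** The method of section 2 also applies to the $\sigma$-ideal $\mathcal E$ generated by the closed null sets.

**Proposition.** *Theorems 2.1 and 2.2 remain true if "Cohen real over $V$" is replaced throughout, including in 1.2, by "real belonging to no closed null set coded in $V$".*

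**Proof.** Change the notion of a code. It is now an interval partition $\mathcal I$ together with sets $F_I\subseteq2^I$, each containing at least half of $2^I$. A real $x$ matches the code on $I$ if $x{\restriction}I\in F_I$. The sets $C(u,m)$ are then closed and null.

Conversely, let $X$ be closed and null. Given $n$, the set $\{x{\restriction}[n,n');\ x\in X\}$ contains at most half of $2^{[n,n')}$ once $n'$ is large enough. So $X\subseteq C(u,0)$ for some code $u$. This replaces (a).

For (b), let $u_0,u_1,\dots$ be codes. Take the $j$-th interval $J$ so long that, for each $i\le j$, all but a fraction $2^{-i-2}$ of the patterns in $2^J$ match $u_i$ somewhere inside $J$. Let $F_J$ consist of the patterns that do so for every $i\le j$. Facts (c) and (d) are unchanged.

The only other code constructed in section 2 is the one in Case 1 of Lemma 1. There, make each $J_l$ include two intervals of $u$. Let $v$ be matched on $J_{2l}\cup J_{2l+1}$ by exactly those patterns that match $u$ inside both halves. These form a fraction at least $9/16$ of all patterns. The remaining arguments use only (a)–(d). $\square$

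**4.2.** The corresponding statement is false for some $\sigma$-ideals generated by closed sets. For the ideal of countable sets, it would say that a limit stage adds no real unless an earlier stage does, and this fails by [KS]. However, Theorem 2.1 and [JR] show that it holds for both of the classical ccc ideals.

**Question.** *Is there a Suslin ccc forcing whose generic reals over $V$ can first appear at a limit stage of a countable support iteration of proper forcings? What about Hechler forcing?*

In the iteration of $\mathbb H$, the first Cohen real appears at stage $2$. Theorem 2.1 excludes stage $\omega$ for every proper forcing, but it says nothing about stage $\omega+1$.

**Question.** *Is there a Suslin proper forcing whose countable support iteration first adds a Cohen real at an infinite stage?*
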